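\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\cB{{\mathcal B}}
\newcommand\cD{{\mathcal D}}
\newcommand\cE{{\mathcal E}}
\newcommand\cI{{\mathcal I}}
\newcommand\cT{{\mathcal T}}
\newcommand\cY{{\mathcal Y}}
\newcommand\cZ{{\mathcal Z}}
\newcommand\jb[1]{\langle #1\rangle}
\newcommand\ls{\lesssim}

\begin{document}

\title[Scattering and failure of scattering]{Scattering and failure of scattering for the nonlinear Schr\"odinger equation when the solution may vanish}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cazenave and Naumkin proved that, for $\alpha>\frac2N$, rapidly oscillating initial values that do not vanish produce scattering solutions of $iu_t+\Delta u+\lambda|u|^\alpha u=0$ on $\R^N$. We remove the nonvanishing hypothesis when $N\ge4$, $\alpha<\frac4N$ and $N\alpha^2+(N+2)\alpha>4$. This proves the low energy scattering conjecture in dimension four. We also show that the conjecture is false in every dimension $N\ge49$: if $\lambda>0$ and $\frac2N<\alpha\le\min\{\frac4{N+12},\frac1{24}\}$, then every neighborhood of $0$ in the Schwartz space contains an initial value whose solution does not scatter.
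\end{abstract}

\maketitle

\section{Introduction}

We consider the large time behavior of the solutions of
\begin{equation}\label{NLS}
\begin{cases}
iu_t+\Delta u+\lambda|u|^\alpha u=0\\ u(0,x)=u_0
\end{cases}
\end{equation}
on $\R^N$, where $\lambda\in\C$ and $\frac2N<\alpha<\frac4N$. A solution \emph{scatters} in a given space if $e^{-it\Delta}u(t)$ converges in that space as $t\to\infty$. We write $\Sigma=H^1(\R^N)\cap L^2(\R^N,|x|^2dx)$.

The low energy scattering conjecture, stated in \cite{CCDW,CN}, asserts that for every $\alpha>\frac2N$ all initial values that are small in a suitable norm produce global solutions that scatter. It holds if $N\le3$ \cite{CW,GOV,NO}. For $N\ge4$ and general $\lambda$, the best results known to us require $\alpha>\alpha_1$ \cite{GOV,NO} or $\alpha>\alpha_2$ \cite{CCDW}, where $\alpha_1,\alpha_2>\frac2N$ are defined by
\[
2\alpha_1^2+(N+2)\alpha_1=4,\qquad N\alpha_2^2+N\alpha_2=4 .
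\]
The obstacle is the limited smoothness of $|u|^\alpha u$ at $u=0$, whose effect on the local theory is analyzed in \cite{CDW,PT}. The defocusing case $\lambda<0$ is special: there, all solutions in $\Sigma$ scatter in $L^2$ \cite{TY}, and even in $H^1$ \cite{BGTV}.

Cazenave and Naumkin \cite[Theorem~1.3]{CN} reached every $\alpha>\frac2N$ by using solutions that have no zeros. They take $u_0=e^{ib|x|^2/4}v_0$, where $v_0$ belongs to a weighted space $\mathcal X\subset H^3\cap\Sigma$ of high regularity and satisfies
\begin{equation}\label{NV}
\inf_{x\in\R^N}\jb x^n|v_0(x)|>0
\end{equation}
for the exponent $n$ of the weight. They show that for large $b$ the solution is global, scatters in $\Sigma$, and decays like $t^{-N/2}$ in $L^\infty$.

In this paper we ask whether \eqref{NV} is needed. Let
\begin{equation}\label{astar}
\alpha_*=\frac8{N+2+\sqrt{N^2+20N+4}}
\end{equation}
be the positive root of $N\alpha^2+(N+2)\alpha=4$. We prove the following two theorems.

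\begin{thm}\label{T1}
Let $N\ge4$, $\alpha_*<\alpha<\frac4N$ and $\lambda\in\C$. There exists $c>0$ with the following property. If $v_0\in H^3(\R^N)\cap\Sigma$ and $b\ge1$ satisfy
\begin{equation}\label{small}
\|v_0\|_{H^3}+\|v_0\|_{H^3}^{\alpha+1}\le c\,b^{\frac2\alpha-\frac N2},
\end{equation}
then the $H^1$ solution of \eqref{NLS} with $u_0=e^{ib|x|^2/4}v_0$ belongs to $C([0,\infty),\Sigma)$ and scatters in $\Sigma$. Moreover,
\[
\sup_{t\ge0}\,(1+t)^{N(\frac12-\frac1q)}\|u(t)\|_{L^q}<\infty
\]
for $2\le q\le\frac{2N}{N-4}$, including $q=\infty$ if $N=4$.
\end{thm}

\begin{thm}\label{T2}
Let $\lambda>0$, $N\ge49$ and
\begin{equation}\label{H2}
\frac2N<\alpha\le\min\Bigl\{\frac4{N+12},\frac1{24}\Bigr\}.
\end{equation}
Every neighborhood of $0$ in $\mathcal S(\R^N)$ contains a radial function $u_0\in C^\infty_c(\R^N)$ such that the (global) solution of \eqref{NLS} satisfies
\[
\liminf_{t\to\infty}\int_{|x|\le R}|u(t,x)|^2dx>0
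\]
for some $R<\infty$. In particular, $u$ does not scatter, even in $L^2(\R^N)$.
\end{thm}

\begin{rem}
We compare these statements with earlier work.
\begin{enumerate}[{\rm(i)}]
\item Theorem~\ref{T1} applies to every $v_0\in H^3\cap\Sigma$ once $b$ is large. With $b=1$, it applies to all small $u_0\in H^3\cap L^2(|x|^6dx)$.

\item If $N=4$, then $\alpha_*=\frac12=\frac2N$. Thus for $\frac12<\alpha<1$ the full conclusion of \cite[Theorem~1.3]{CN} holds without \eqref{NV}. Since low energy scattering is classical for $\alpha\ge1$, the conjecture is true in dimension four.

\item One has $\alpha_*<\min\{\alpha_1,\alpha_2\}$ for all $N\ge4$. As $N\to\infty$, the numbers $4/\alpha_1$, $4/\alpha_2$ and $4/\alpha_*$ are $N+2$, $N+4$ and $N+6$, up to $o(1)$. For $\lambda>0$, the two theorems therefore locate the threshold of low energy scattering at $\frac4{N+O(1)}$, and not at $\frac2N$.

\item If $\lambda>0$, standing waves can be arbitrarily small in spaces with a weight $\jb x^s$, $s<\frac2\alpha-\frac N2$; see e.g.\ \cite[Remark~1.9]{BFGV}. A stronger weight removes that obstruction. Theorem~\ref{T2} excludes every norm that is continuous on $\mathcal S(\R^N)$. In particular, \eqref{NV} cannot in general be replaced by any condition such as \eqref{small} involving only $b$ and $\|v_0\|_{\mathcal X}$.

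\item We do not decide the conjecture for $5\le N\le48$, and we have not tried to optimize the constant $\frac1{24}$ in \eqref{H2}.
\end{enumerate}
\end{rem}

For Theorem~\ref{T1} we apply the pseudo-conformal transformation, as in \cite{CW,CN}, and estimate the transformed solution in $W^{2,r}$ for some $r>2$. Norms that are not Strichartz admissible were used for this problem, with one derivative, in \cite{CCDW}. Following Kato \cite{Kato}, we trade two space derivatives for one time derivative. The difficulty is that the transformed equation has a singular coefficient whose derivative is not integrable. We cancel the resulting term exactly, by a change of unknown of normal form type (cf.\ \cite{Sh}) built from the holomorphic extension of that coefficient. To estimate the correction, we use that $|v|^\alpha v$ has almost $\frac1r$ more derivatives in $L^r$ than the chain rule gives. This phenomenon goes back to \cite{BM} and was brought to the local theory of \eqref{NLS} in \cite{PT}.

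For Theorem~\ref{T2} we start from a small approximate solution which, like the solutions in \cite{CN}, has no zeros. The exception is one very late instant, when it vanishes on finitely many spheres. The singularity of $|u|^\alpha u$ on each sphere acts as a source of slow waves. The size of this source is a power of the time that does not depend on $N$, while the mass of a standing wave of comparable width is a power that does. In high dimension the source is therefore strong enough to create a standing wave, and we choose the spheres so that the emitted wave approximates the ground state. An almost monotone energy then shows that it never disperses.

The linear estimates are in Section~\ref{sLin} and the nonlinear ones in Section~\ref{sNL}. Theorem~\ref{T1} is proved in Section~\ref{sT1}; it uses only Proposition~\ref{Pcomp}. Section~\ref{sZ} constructs the approximate solution, and Section~\ref{sT2} proves Theorem~\ref{T2}. Appendix~\ref{sA} contains elementary inequalities.

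\medskip\noindent{\bf Notation.}
We set
\[
F(z)=|z|^\alpha z,\quad p=\alpha+1,\quad \gamma=2-\frac{N\alpha}2\in(0,1),\quad \beta_q=N\Bigl(\frac12-\frac1q\Bigr).
\]
The real differential of $F$ is $F'$, the $L^q(\R^N)$ norm is $\|\cdot\|_q$, and $\jb x=(1+|x|^2)^{1/2}$. We write $\nabla^l$ for the space derivatives, and $D^l$ for the space-time derivatives, of order $l$. We use freely the estimate $\|e^{it\Delta}f\|_q\ls|t|^{-\beta_q}\|f\|_{q'}$, $q\ge2$, and Strichartz's estimates for the admissible pairs $(2/\beta_q,q)$, $0\le\beta_q<1$; see \cite{Caz}. Finally,
\[
\cD f(t)=i\int_0^te^{i(t-\sigma)\Delta}f(\sigma)\,d\sigma,\qquad J=x+2it\nabla,\qquad f^\sharp=|f|+|Jf|,
\]
and $J^2=J\cdot J$. The operator $J$ commutes with $i\partial_t+\Delta$ and with $\cD$.

\section{Estimates for the linear Schr\"odinger equation}\label{sLin}

In this section we assume \eqref{H2}, so that $\gamma\ge6\alpha$. Define $\beta,r,a,k$ by
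\begin{equation}\label{expo}
\beta=\beta_r=\frac{1-\alpha}p,\qquad a=\frac2\beta,\qquad \frac pk=1-\frac{3\alpha}4 .
\end{equation}
Then $\frac34<\beta<\frac1k<\frac1p$. Moreover $\beta_{\alpha+2}\le1-3\alpha\le\beta<\beta_{2p}$, so that $r'\le\frac rp\le2$. Let
\[
\|f\|_\cZ=\|f\|_{L^k((0,1),L^r)}+\sup_{t\ge1}\bigl(t^\beta\|f(t)\|_r+t^{N/2}\|f(t)\|_\infty\bigr).
\]
With $\varpi(t)=(t-1)_+$ and $\frac1{a_1}=\frac1a+\frac\alpha k$, we also define, on $(0,3)$ or a subinterval,
\begin{align*}
\|f\|_S&=\|f\|_{L^\infty L^2}+\|f\|_{L^aL^r},&\|f\|_{S_1}&=\|f\|_{L^{a_1}L^{r/p}},\\
\|f\|_\cY&=\|f\|_{L^kL^r}+\|\varpi f\|_{L^aL^r},&\|f\|_{\cY_1}&=\|f\|_{L^1L^{r/p}}+\|\varpi f\|_{S_1}.
\end{align*}
Note that $\|f\|_\cY\ls\min\{\|f\|_S,\|f\|_\cZ\}$. Let $\mu_R$ be the uniform probability measure on $\{|x|=R\}$, and set $\Phi_{\sigma,R}(t)=1_{\{t>\sigma\}}e^{i(t-\sigma)\Delta}\mu_R$. The main result of this section concerns sources carried by spheres.

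\begin{prop}\label{Psph}
Let $K=\{R_-\le|x|\le R_+\}$ with $0<R_-<R_+<\infty$. If $R,R'\in[R_-,R_+]$, $\sigma\ge0$ and $\epsilon=\sigma+|R-R'|\le\frac14$, then
\begin{equation}\label{sph1}
\|\Phi_{0,R}\|_\cZ\ls1,\qquad\|\Phi_{\sigma,R'}-\Phi_{0,R}\|_\cZ\ls\epsilon^{\frac\alpha{16p}}.
\end{equation}
For radial functions supported in $K$,
\begin{equation}\label{sph2}
\|e^{it\Delta}f\|_{L^\infty(K)}\ls|t|^{-1/2}\|f\|_1,\qquad\|\cD f\|_S\ls\|f\|_{L^{4/3}L^1}.
\end{equation}
\end{prop}

\begin{proof}
We have
\[
e^{it\Delta}\mu_R=(4\pi it)^{-N/2}e^{i\frac{|x|^2+R^2}{4t}}\,\mathfrak j\Bigl(\frac{R|x|}{2t}\Bigr),\qquad \mathfrak j(\xi)=\int e^{i\xi x_1}d\mu_1,
\]
and $|\mathfrak j(\xi)|+|\mathfrak j'(\xi)|\ls\jb\xi^{-(N-1)/2}$. Hence $|e^{it\Delta}\mu_R|\ls M:=|t|^{-N/2}\jb{x/t}^{-(N-1)/2}$. Since $\beta>\frac34$, we have $\|\jb{x/t}^{1/4}M\|_q\ls|t|^{-\beta_q}$ for $q=r$ and $q=\infty$. The first inequalities in \eqref{sph1} and \eqref{sph2} follow.

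For $t\ge2\sigma$, the derivatives of $\Phi_{\sigma,R}$ in $\sigma$ and $R$ are $O((1+t^{-2})\jb{x/t}^2M)$. Thus for $t\ge\epsilon^{1/4}$,
\[
|\Phi_{\sigma,R'}-\Phi_{0,R}|\ls\min\{1,\epsilon^{1/2}\jb{x/t}^2\}M\le\epsilon^{1/16}\jb{x/t}^{1/4}M.
\]
On $(0,\epsilon^{1/4})$, the $L^kL^r$ norm of each function is $O(\epsilon^{(1/k-\beta)/4})$, and $\frac1k-\beta=\frac\alpha{4p}$. This proves \eqref{sph1}.

By the first inequality in \eqref{sph2} and the Hardy--Littlewood--Sobolev inequality,
\[
\Bigl\|\int_Ie^{-i\sigma\Delta}f\,d\sigma\Bigr\|_2^2\ls\iint\frac{\|f(\sigma)\|_1\|f(\sigma')\|_1}{|\sigma-\sigma'|^{1/2}}\,d\sigma d\sigma'\ls\|f\|_{L^{4/3}L^1}^2
\]
for every interval $I$. We conclude by Strichartz's estimate and the Christ--Kiselev lemma \cite{CK}: an integral operator bounded from $L^{4/3}_t$ to $L^a_t$, $a>\frac43$, remains bounded when its kernel is restricted to $\sigma<t$.
\end{proof}

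The next lemma will handle waves that are small in $L^r$ but large in $L^2$. See \cite{CVV} for a related local theory of solutions of infinite mass.

\begin{lem}\label{LG}
Let $(X,X_1)$ be $(S,S_1)$ or $(\cY,\cY_1)$, and let $\tau\le3$. Then $\|\cD f\|_{X(0,\tau)}\ls\|f\|_{X_1(0,\tau)}$. Moreover, suppose $\|V\|_{L^k((0,\tau),L^r)}\le M$ and $f\in X(0,\tau)$ satisfies
\[
\|f\|_{X(0,t)}\le c+M\bigl\||V|^\alpha f\bigr\|_{X_1(0,t)}\quad\text{for all }t\le\tau.
\]
Then $\|f\|_{X(0,\tau)}\le C(M)\,c$.
\end{lem}

\begin{proof}
We have $2\le(r/p)'\le r$ and $\frac1{a_1}\le1-\frac\beta2$. So $\cD:S_1\to S$ is bounded, by Strichartz's estimate and H\"older's inequality in time. Next, $L^{r/p}\subset L^{r'}+L^2$, and $e^{it\Delta}$ maps both $L^{r'}$ and $L^2$ into $L^k((0,3),L^r)$, since $k\beta<1$. Thus $\cD:L^1L^{r/p}\to L^kL^r$ is bounded. Likewise $te^{it\Delta}$ maps both spaces into $L^a((0,3),L^r)$. As $\varpi$ is Lipschitz, we get $\|\varpi\cD f-\cD(\varpi f)\|_{L^aL^r}\ls\|f\|_{L^1L^{r/p}}$. This proves the first statement.

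On every interval, H\"older's inequality gives $\||V|^\alpha f\|_{X_1}\ls\|V\|_{L^kL^r}^\alpha\|f\|_X$. The second statement follows by dividing $(0,\tau)$ into $C(M)$ intervals on which the norm of $V$ is small, and absorbing on each in turn.
\end{proof}

Given an integer $n>N$, let $\cB$ be the Fr\'echet space of smooth functions $f$ such that $\jb x^n\nabla^lf\in L^\infty$ for all $l$.

\begin{lem}\label{Lloc}
\begin{enumerate}[{\rm(i)}]
\item The operators $e^{is\Delta}$, $|s|\le1$, are equicontinuous on $\cB$.
\item Let $1<\nu<2$ and let $K$ be compact. Let $f$ be smooth on $(-\infty,0)\times\R^N$, supported in $[-1,0)\times K$, with $|D^lf|\le C_l|s|^{-1-\nu l}$ for all $l$. Then $U(s)=\int_{-1}^se^{i(s-\sigma)\Delta}f(\sigma)\,d\sigma$ satisfies $|\nabla^lU|\le C\jb x^{-n}$ for $-1\le s<0$ and $\operatorname{dist}(x,K)\ge\rho>0$. The constant depends only on $l,n,\rho,\nu,K$ and the $C_j$.
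\end{enumerate}
\end{lem}

\begin{proof}
(i) Write $e^{is\Delta}f=K_s*(1-\Delta)^jf$, with $\widehat K_s=e^{-is|\xi|^2}\jb\xi^{-2j}$. For large $j$, $|K_s(x)|\ls\jb x^{-n-N-1}$ uniformly in $|s|\le1$.

(ii) We have
\[
\nabla^lU(s,x)=\lim_{\epsilon\downarrow0}\int_\epsilon^1\!\!\int_K(4\pi i\tau)^{-N/2}e^{i\frac{|x-y|^2}{4\tau}}\nabla^lf(s-\tau,y)\,dy\,d\tau.
\]
The exponential is reproduced by $4i\tau^2|x-y|^{-2}\partial_\tau$. Integrate by parts $M$ times in $\tau$. For fixed $(s,x)$, the boundary terms at $\tau=\epsilon$ tend to $0$, since the phase is nonstationary in $y$. As $|s-\tau|\ge\tau$, the new integrand is
\[
O\bigl(|x-y|^{-2M}\tau^{(2-\nu)M-\frac N2-1-\nu l}\bigr).
\]
It suffices to take $M$ large.
\end{proof}

\section{Two nonlinear estimates}\label{sNL}

The first estimate is the one needed for Theorem~\ref{T1}. For $0<\sigma<2$ we set
\[
[f]_{\sigma,\rho}=\|f\|_\rho+\sup_{y\ne0}|y|^{-\sigma}\|f(\cdot+y)+f(\cdot-y)-2f\|_\rho .
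\]

\begin{prop}\label{Pcomp}
Let $\mu>0$, $2\le r<\infty$ and $1<\rho\le r\le(1+\mu)\rho$. If
\[
0<\sigma<\min\Bigl\{2,1+\mu+\frac1\rho\Bigr\},\qquad\sigma+(1+\mu)\Bigl(\frac Nr-2\Bigr)<\frac N\rho,
\]
then $[\,|v|^\mu v\,]_{\sigma,\rho}\ls\|v\|_{W^{2,r}}^{1+\mu}$ for all $v\in W^{2,r}(\R^N)$.
\end{prop}

\begin{proof}
By density and homogeneity we may assume $v\in C_c^\infty$ and $\|v\|_{W^{2,r}}=1$. Set $\kappa=1+\mu-\frac\sigma2$ and define $q$ by
\begin{equation}\label{hol}
\frac1\rho=\frac\sigma{2r}+\frac\kappa q .
\end{equation}
The assumptions give $r\le q<\infty$ and $\frac Nq>\frac Nr-2$. So $\|v\|_q\ls1$, and $\||v|^{1+\mu}\|_\rho\ls1$ by \eqref{hol}.

Let $\ell=|y|$, and let $'$ denote the derivative in the direction $y/\ell$. Let $f$ be the convolution of $v$ with an even mollifier at scale $\ell$, and set
\[
R_\pm=v(\cdot\pm y)-f\mp\ell f',\qquad M=|v(\cdot+y)|+|v(\cdot-y)|+|f|+\ell|f'|.
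\]
Then $\|R_\pm\|_r\ls\ell^2$, $\|M\|_q\ls1$ and $|R_\pm|\le M$. The second difference of $|v|^\mu v$ is bounded by a constant times
\[
M^\mu(|R_+|+|R_-|)+(|f|+\ell|f'|)^{\mu-1}\ell^2|f'|^2 .
\]
Since $M^\mu|R_\pm|\le M^\kappa|R_\pm|^{\sigma/2}$, the first term is $O(\ell^\sigma)$ in $L^\rho$, by \eqref{hol}. The second is at most $\ell^\sigma H$, where $H=(|f|+\ell|f'|)^{1+\mu-\sigma}|f'|^\sigma$. It remains to show that $\|H\|_\rho\ls1$.

If $\sigma\le1+\mu$, then $\|H\|_\rho\le\|M\|_q^{1+\mu-\sigma}\|f'\|_m^\sigma$ with $\frac2m=\frac1q+\frac1r$. By Lemma~\ref{LA1} with $\nu=0$, $\|f'\|_m^2\ls\|f\|_q\|f''\|_r\ls1$.

If $\sigma>1+\mu$, then $H^\rho\le|f|^\nu|f'|^{\sigma\rho}$, where $\nu=\rho(1+\mu-\sigma)\in(-1,0)$ and $\sigma\rho\ge r\ge2$. Lemma~\ref{LA1} and \eqref{hol} give $\|H\|_\rho\ls\||f|^\kappa|f''|^{\sigma/2}\|_\rho\ls1$.
\end{proof}

Let $Q\in\mathcal S(\R^N)$ be the positive radial solution of $\Delta Q-Q+Q^p=0$, and set $E(w)=\|\nabla w\|_2^2-\frac2{\alpha+2}\|w\|_{\alpha+2}^{\alpha+2}$. Since $\alpha<\frac4N$, $E(Q)<0$; see \cite[Chapter~8]{Caz}. The second estimate is a weak form of stability of $e^{it}Q$ in the norm
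\[
\|f\|_{(t)}=\|f\|_2+t^{-1}\|J(t)f\|_2,
\]
which does not control the energy. The functional in the proof is modeled on propagation estimates in linear scattering theory \cite{Graf} and on the monotonicity formulas of \cite{MMT}.

\begin{prop}\label{Ptrap}
Let $N\ge3$. There exist $\kappa_0,R_0>0$ with the following property. Let $w\in C([3,\infty),\Sigma)$ be a radial solution of $iw_t+\Delta w+F(w)=-e$, with $e\in L^1_{\rm loc}([3,\infty),\Sigma)$. Suppose that
\[
\|w(3)-e^{3i}Q\|_{(3)}\le\kappa_0,\qquad\|e(t)\|_{(t)}\le A(t)\bigl(1+\|w(t)\|_{(t)}\bigr),\qquad\int_3^\infty A\le\kappa_0 .
\]
Then $\inf_{t\ge3}\|w(t)\|_{L^2(|x|\le R_0)}>0$.
\end{prop}

\begin{proof}
Let $\vartheta$ be smooth and nondecreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For $R\ge1$, define a radial convex function $\Theta$ by $\Theta(0)=0$ and $\nabla\Theta(y)=\frac y2\vartheta(|y|/R)$. It vanishes for $|y|\le R$, and $|\Delta\Theta|\le C$, $|\Delta^2\Theta|\le CR^{-2}$. The function $\Omega=y\cdot\nabla\Theta-\Theta-|\nabla\Theta|^2$ has radial derivative $\Theta''(|y|-2\Theta')\ge0$, which vanishes for $|y|\ge2R$. So $\Omega$ is nonnegative and bounded. Set $\varphi(t,x)=t\Theta(x/t)$, $\nabla_\varphi=\nabla-i\nabla\varphi$ and
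\begin{align*}
H(t)&=E(w)-\int\varphi_t|w|^2-2\int\nabla\varphi\cdot\operatorname{Im}(\bar w\nabla w)\\
&=\|\nabla_\varphi w\|_2^2+\int\Omega(x/t)|w|^2-\frac2{\alpha+2}\|w\|_{\alpha+2}^{\alpha+2}.
\end{align*}
The operator $\nabla_\varphi-\frac1{2it}J$ is multiplication by a function bounded by $R$. Hence $\|f\|_2+\|\nabla_\varphi f\|_2$ is equivalent to $\|f\|_{(t)}$, with constants depending on $R$. Also $|\nabla|f||\le|\nabla_\varphi f|$.

With $y=x/t$, we have $t\nabla^2\varphi=\nabla^2\Theta$, $t\nabla\varphi_t=-\nabla^2\Theta\,y$ and $t\varphi_{tt}=\nabla^2\Theta(y,y)$. The standard energy and localized virial identities therefore give
\begin{equation}\label{mono}
H'=-\frac1{t^3}\int\nabla^2\Theta(Jw,\overline{Jw})+\int\Delta^2\varphi\,|w|^2+\frac{2\alpha}{\alpha+2}\int\Delta\varphi\,|w|^{\alpha+2}+H_e,
\end{equation}
where $H_e$ is the differential of $H$ with respect to $w$ in the direction $ie$. The first term is nonpositive. The second expression for $H$ shows that $|H_e|\le C_R(\|w\|_{(t)}+\|w\|_{(t)}^p)\|e\|_{(t)}$.

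Consider an interval $[3,t_1]$ on which $H\le0$ and $\|w\|_2\le2\|Q\|_2$. The Gagliardo--Nirenberg inequality for $|w|$ gives $\|\nabla_\varphi w\|_2^2\ls\|\nabla_\varphi w\|_2^{N\alpha/2}$. So $\|\nabla_\varphi w\|_2\le C$, with $C$ independent of $R$. By \eqref{rad},
\begin{equation}\label{tail}
\int_{|x|\ge\rho}|w|^{\alpha+2}\le C\rho^{-(N-1)\alpha/2}\qquad(\rho>0).
\end{equation}
Using \eqref{tail} with $\rho=Rt$ in \eqref{mono}, we obtain
\[
H'\le CR^{-2}t^{-3}+Ct^{-1}(Rt)^{-(N-1)\alpha/2}+C_RA(t),\qquad\frac d{dt}\|w\|_2\le C_RA(t).
\]
Moreover $H(3)\le E(Q)+o(1)+C_R\kappa_0$, where $o(1)\to0$ as $R\to\infty$. Choosing $R$ large and then $\kappa_0$ small, we get $H\le\frac12E(Q)$ and $\|w\|_2\le\frac32\|Q\|_2$ on $[3,t_1]$. By continuity these bounds hold for all $t\ge3$.

It follows that $\|w(t)\|_{\alpha+2}$ is bounded from below. By \eqref{tail}, so is the norm of $w(t)$ in $L^{\alpha+2}(|x|\le R_0)$ for large $R_0$. Since $w$ is bounded in $L^{2N/(N-2)}$, H\"older's inequality completes the proof.
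\end{proof}

\section{Proof of Theorem~\ref{T1}}\label{sT1}

Let $T=\frac1b\le1$ and $h(t)=(1-bt)^{-\gamma}$. The pseudo-conformal transformation
\begin{equation}\label{pc}
u(t,x)=(1+bt)^{-N/2}e^{i\frac{b|x|^2}{4(1+bt)}}v\Bigl(\frac t{1+bt},\frac x{1+bt}\Bigr)
\end{equation}
turns \eqref{NLS} into
\begin{equation}\label{NLSv}
iv_t+\Delta v+\lambda h(t)F(v)=0,\qquad v(0)=v_0.
\end{equation}
If $v\in C([0,T],\Sigma)$, then $u\in C([0,\infty),\Sigma)$ and $u$ scatters in $\Sigma$ \cite[Proposition~3.14]{CW}. We prove that this is the case, and that $v$ is bounded in $W^{2,r}$ for some $r>2$. The decay estimate then follows from \eqref{pc} and Sobolev's embedding.

\medskip\noindent{\bf Step 1.} Choice of exponents. In this section $\beta$ and $r$ are not those of \eqref{expo}. The condition $\alpha>\alpha_*$ is equivalent to $\gamma<\frac{3\alpha}p$, and also to $\frac{(N-4)\alpha}{2(\alpha+2)}<1-\gamma$. So we can fix $r\in(2,\alpha+2)$ such that $\beta=\beta_r$ satisfies
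\[
\frac{(N-4)\alpha}{2(\alpha+2)}<\beta<1-\gamma .
\]
The first inequality means that $\alpha(\frac Nr-2)<2\beta$. Since $\frac{N\alpha}{2\beta}>r$, we get $W^{2,r}\hookrightarrow L^{N\alpha/2\beta}$. Hence
\begin{equation}\label{pot}
\||v|^\alpha f\|_{r'}\ls\|v\|_{W^{2,r}}^\alpha\|f\|_r .
\end{equation}
Next, $7\gamma\le5+4\alpha$. This follows from $\gamma<1$ if $\alpha\ge\frac12$, and from $\gamma<\frac{3\alpha}p$ if $\alpha\le\frac12$. As $\frac1r>\frac12-\frac{1-\gamma}4$, we deduce that $2\gamma<p+\frac1r$. Fix $\sigma$ with
\[
2\gamma<\sigma<\min\Bigl\{2-2\beta,\,p+\frac1r\Bigr\}.
\]
Using $\frac N{r'}=\frac Nr+2\beta$, we see that Proposition~\ref{Pcomp} applies with $(\mu,\rho)=(\alpha,r)$ and with $(\mu,\rho)=(2\alpha,r')$. Thus
\begin{equation}\label{bes}
[F(v)]_{\sigma,r}\ls\|v\|_{W^{2,r}}^p,\qquad[\,|v|^{2\alpha}v\,]_{\sigma,r'}\ls\|v\|_{W^{2,r}}^{1+2\alpha}.
\end{equation}
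Let $K_0$ be the left-hand side of \eqref{small}. Since $H^2\hookrightarrow L^{2/(1-\alpha)}$, H\"older's inequality gives $\|F(v_0)\|_{H^1}\ls K_0$.

\medskip\noindent{\bf Step 2.} The local solution. We use the standard theory for $\alpha<\frac4N$ (\cite{Kato}, \cite[Chapters~4--6]{Caz}), which is unaffected by the factor $h$, smooth on $[0,T)$. It provides a maximal solution
\[
v\in C([0,T_*),H^2\cap\Sigma)\cap C^1([0,T_*),L^2),\qquad T_*\le T,
\]
such that $v$, $\nabla v$, $xv$ and $v_t$ belong locally to the Strichartz spaces. If $T_*<T$, then $\|v(t)\|_2$ is unbounded.

We claim that $v\in C([0,T_*),W^{2,r})$. Let $q=\alpha+2$ and work on a compact interval $[0,t_1]\subset[0,T_*)$. Since $v_t(0)\in H^1$ and $v$ is bounded in $L^q$, Duhamel's formula for $v_t$ gives
\[
\|v_t(t)\|_q\le C+C\int_0^t(t-s)^{-\beta_q}\|v_t(s)\|_q\,ds.
\]
As $\|v_t\|_q$ is integrable, iterating this inequality shows that it is bounded. If $v$ is bounded in $W^{2,\rho}$ with $\rho\ge2$, then Sobolev's embedding bounds $F(v)$ in $L^{\rho_1}$ whenever $0\le\frac N\rho-\frac N{\rho_1}\le2\alpha$. Starting from $\rho=2$ and using \eqref{NLSv} finitely many times, we find that $v$ is bounded in $W^{2,q}$. The claim follows by interpolation with $H^2$.

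\medskip\noindent{\bf Step 3.} The change of unknown. The function $h$ is holomorphic for $\operatorname{Re}t<T$, and $|h'(t+i\tau)|=\gamma T^\gamma|T-t-i\tau|^{-\gamma-1}$. Define
\[
B(t)=-i\int_0^\infty h'(t+i\tau)\,(1-e^{\tau\Delta})\,d\tau .
\]
The heat kernel is even, so $\|(1-e^{\tau\Delta})f\|_\rho\ls\min\{1,\tau^{\sigma/2}\}[f]_{\sigma,\rho}$. As $\sigma>2\gamma$, we obtain
\begin{equation}\label{Best}
\|B(t)f\|_\rho\ls h(t)\|f\|_\rho,\qquad\|B(t)f\|_\rho\ls T^\gamma[f]_{\sigma,\rho}.
\end{equation}
We have $h-B=-i\int_0^\infty h'(t+i\tau)e^{\tau\Delta}d\tau$. An integration by parts in $\tau$ gives
\[
\Delta(h-B)=ih'(t)-\int_0^\infty h''(t+i\tau)e^{\tau\Delta}d\tau=iB'.
\]
Set $G=\lambda F(v)$ and $\xi=\Delta v+BG$. In the sense of distributions,
\[
i\xi_t=-\Delta(\Delta v+hG)+\Delta(h-B)G+iBG_t=-\Delta\xi+iBG_t .
\]
Therefore
\begin{equation}\label{xi}
\xi(t)=e^{it\Delta}\xi(0)+\int_0^te^{i(t-s)\Delta}B(s)G_t(s)\,ds,
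\end{equation}
and $\|\xi(0)\|_{H^1}\ls K_0$. By \eqref{NLSv},
\begin{equation}\label{Gt}
G_t=\lambda F'(v)(i\Delta v)+\lambda(i\lambda-\alpha\operatorname{Im}\lambda)\,h\,|v|^{2\alpha}v .
\end{equation}

\medskip\noindent{\bf Step 4.} Conclusion. Let $K=K(t)=\sup_{[0,t]}\|v\|_{W^{2,r}}$. We apply the first estimate in \eqref{Best} to the first term of \eqref{Gt}, and the second estimate to the second term and to $G$. With \eqref{pot} and \eqref{bes}, this gives for $s\le t$
\[
\|BG_t(s)\|_{r'}\ls h(s)\bigl(K^p+T^\gamma K^{1+2\alpha}\bigr),\qquad\|BG(s)\|_r\ls T^\gamma K^p .
\]
Since $\beta+\gamma<1$, we have $\int_0^t(t-s)^{-\beta}h(s)\,ds\ls T^\gamma$. We estimate $\|\xi\|_r$ by \eqref{xi} and $\|v\|_r$ by Duhamel's formula, using $H^1\hookrightarrow L^r$. Since $\Delta v=\xi-BG$, the result is
\[
K\le CK_0+C\bigl(T^\gamma K^\alpha+T^{2\gamma}K^{2\alpha}\bigr)K .
\]
Condition \eqref{small} reads $T^\gamma K_0^\alpha\le c^\alpha$. If $c$ is small, the continuity of $K$ gives $K\le2CK_0$ on $[0,T_*)$.

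Finally, with $a=2/\beta$, estimate \eqref{pot} and $\|h\|_{L^{1/(1-\beta)}(0,T)}\ls T^\gamma$ yield
\[
\|h|v|^\alpha f\|_{L^{a'}L^{r'}}\ls c^\alpha\|f\|_{L^aL^r}.
\]
We apply Strichartz's estimates to $v$, to $\nabla v$, and then to $xv$, whose equation has the additional source $2\nabla v$. These three functions belong to $L^a((0,T_*),L^r)$ and have limits in $L^2$ as $t\uparrow T_*$. Hence $T_*=T$ and $v\in C([0,T],\Sigma)$. \qed

\section{The wave emitted by the zeros}\label{sZ}

From now on we assume \eqref{H2} and use the notation of Section~\ref{sLin}. We set $\theta=\alpha^2/p$ and $\cE(z,\zeta)=F(z+\zeta)-F(z)-F(\zeta)$. The following proposition is written at the scale where the standing wave to be created has size one. Functions defined for $t\ge t_0$ are extended by $0$ to $t<t_0$.

\begin{prop}\label{Pz}
Let $\kappa>0$ and $m\in\mathbb N$. For arbitrarily large $L$ there exist $t_0\in(0,\frac1{2L})$ and smooth radial functions $z,g,e_0$ on $[t_0,\infty)\times\R^N$ such that
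\[
iz_t+\Delta z+F(z)=g+e_0
\]
and the following properties hold.
\begin{enumerate}[{\rm(i)}]
\item $z,e_0\in C([t_0,\infty),\Sigma)$, $z^\sharp$ is bounded, $\|z(t)\|_\infty\to0$ as $t\to\infty$, and $g$ has compact support in $(\frac1{2L},\frac2L)\times\R^N$.
\item The function $z_0(x)=L^{-2/\alpha}z(t_0,x/L)$ satisfies $\jb x^m|\nabla^lz_0|\le L^{-\theta}$ for $l\le m$.
\item $\|e_0^\sharp\|_{L^1((t_0,\infty),L^2)}\le L^{-1}$.
\item There is a function $A\ge0$ with $\int_{t_0}^\infty A\le L^{-\theta}$ and $\int_{1/2L}^\infty A\le L^{-\frac34-2\theta}$ such that, for $t\neq\frac1L$ and radial $\zeta\in\Sigma$,
\[
\|\cE(z(t),\zeta)\|_2\le A(t)\|\zeta\|_2,\qquad\|\cE(z(t),\zeta)^\sharp\|_2\le A(t)\|\zeta^\sharp\|_2 .
\]
\item $\|(\cD g-e^{it\Delta}Q)^\sharp\|_\cZ\le\kappa$ and $\|(\cD g)^\sharp\|_S\le L^{\frac34+\theta}$.
\end{enumerate}
\end{prop}

We first construct $z$ in pseudo-conformal variables. In this section, implicit constants may depend on everything except the large parameter $L$.

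Fix $n=2m+N+2$, finitely many distinct rational numbers $R_j>0$, and numbers $a_j\in\C\setminus\{0\}$; they will be chosen at the end, independently of $L$. Let $\Gamma=\bigcup_j\{|x|=R_j\}$. Since $\C\setminus\{0\}$ is connected, there is a radial $\psi\in\cB$ that vanishes exactly on $\Gamma$, equals $\jb x^{-n}$ for large $|x|$, and has radial derivative and Laplacian both equal to $a_j$ on $\{|x|=R_j\}$. We let $L\to\infty$ along a sequence such that $LR_j^2\in8\pi\mathbb Z$ for all $j$, and we set
\[
\eta=\frac\theta{10},\quad\delta=L^{\eta-2},\quad\Lambda=L^{2+\frac4p},\quad s_*=-\frac1L,\quad h(s)=\Lambda^\alpha|Ls|^{-\gamma}.
\]
Since $\Lambda^\alpha=L^{6\alpha-4\theta}$, assumption \eqref{H2} gives
\begin{equation}\label{par}
\Lambda^\alpha L^{-\gamma}\le L^{-4\theta},\qquad\Lambda^\alpha\le L^{\frac14-4\theta},\qquad\Lambda^p\delta^{p+2}\le L^{4\eta}.
\end{equation}
With $\gamma'=\max\{\gamma,\frac12+\theta\}$, it follows that $h(s)\le L^{\frac12-\theta}|Ls|^{-\gamma'}$ on $[-1,0)$. Hence
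\begin{equation}\label{hint}
\int_{-1}^0h\ls L^{-\theta},\qquad\int_{-1}^0\frac{h(\sigma)\,d\sigma}{|s-\sigma|^{1/2}}\ls L^{-\theta}\bigl(1+|Ls|^{-1/2}\bigr).
\end{equation}
Fix $\chi_0\in C_c^\infty(\C)$, equal to $1$ on the unit disc, and set
\[
\omega_j(s,x)=|x|-R_j+i(s-s_*),\qquad d=\min\{1,\min_j|\omega_j|\},\qquad\chi=\sum_j\chi_0(\omega_j/\delta).
\]
Let $Z_0=e^{i(s-s_*)\Delta}\psi$. Near $\omega_j=0$ we have $Z_0=a_j\omega_j+O(|\omega_j|^2)$. By Lemma~\ref{Lloc}~(i), $|Z_0-\psi|\ls|s-s_*|\jb x^{-n}$. So there is $T\in(0,1)$, independent of $L$, such that
\begin{equation}\label{low}
|Z_0|\gtrsim d\jb x^{-n}\quad\text{on }[-T,0)\times\R^N .
\end{equation}

We call a family $W=W_L$ of smooth radial functions on $[-T,0)\times\R^N$ \emph{tame} if the following bounds hold uniformly in $L$.
\begin{enumerate}[{\rm(a)}]
\item $|W|\ls d\jb x^{-n}$, $|\nabla W|\ls\jb x^{-n}$ and $\|W(s)\|_{H^2}\ls1$.
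\item For all $l$ and $\rho>0$, $|\nabla^lW|\ls\jb x^{-n}$ where $\operatorname{dist}(x,\Gamma)\ge\rho$.
\item There are a number $C_0$ and a neighborhood of $\Gamma$ in which $|D^lW|\ls|s|^{-\nu l-C_0}$ for all $l$ and all $\nu\in(2-\eta,2)$.
\end{enumerate}
The family $Z_0$ is tame. In a smaller neighborhood of $\Gamma$, a tame family satisfies
\begin{equation}\label{ref}
|D^lW|\ls(d+\delta)|s|^{-\nu l}\quad\text{for all $l$ and all }\nu\in(2-\eta,2).
\end{equation}
Indeed, $|s|^{2-\eta}\ls d+\delta$, as one sees by distinguishing $|s|\le\frac2L$ and $|s|>\frac2L$. Interpolation on a space-time cube of side $c|s|^\nu$ gives, for $M>l$,
\[
|s|^{\nu l}|D^lW|\ls\sup|W|+|s|^{\nu M}\sup|D^MW| .
\]
The first term is $O(d+\delta)$ by (a). So is the second for large $M$, by (c) with a smaller $\nu$.

Choose radial $\phi_j\in C_c^\infty$, equal to $1$ on $\{|x|=R_j\}$ and to $0$ on the other spheres. Writing $U(s,R)$ for the value of $U(s)$ on $\{|x|=R\}$, we set
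\[
\cI f(s)=i\int_{-T}^se^{i(s-\sigma)\Delta}h(\sigma)f(\sigma)\,d\sigma,\qquad\Pi U=U-\sum_jU(s_*,R_j)\,e^{i(s-s_*)\Delta}\phi_j .
\]
Thus $\Pi$ subtracts a free solution, so as to keep the zeros in place.

\begin{lem}\label{Ltame}
Let $Z$ and $W$ be tame, with $|Z|\gtrsim d\jb x^{-n}$, and let $f=(1-\chi)F'(Z)W$. Then $|f|+|\nabla f|\ls\jb x^{-n}$, and $L^\theta\,\Pi\cI f$ is tame. The constants depend on $Z$ and $W$ only through those in the hypotheses.
\end{lem}

\begin{proof}
The derivatives of order $l$ of $F$ are $O(|z|^{p-l})$. On the support of $1-\chi$ we have $d\ge\delta$. On the support of $D\chi$ we have $d\sim\delta\sim|s|^{2-\eta}$. So the chain rule shows that $f$ satisfies (b) and, by (a) and \eqref{ref}, that near $\Gamma$
\begin{gather}
|D^lf|\ls|s|^{-\nu l}\quad\text{for all $l$ and all }\nu\in(2-\eta,2),\label{f1}\\
|f|\ls d,\qquad|\nabla f|\ls1,\qquad|\nabla^2f|\ls d^{\alpha-1}+|\nabla^2Z|+|\nabla^2W|.\label{f2}
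\end{gather}
Let $\phi(x)$ be a radial cutoff, equal to $1$ near $\Gamma$, and supported away from the origin in the region where these bounds hold. Let $\vartheta(s)$ be a cutoff, equal to $0$ near $-T$ and to $1$ on $[-T/2,0]$. Write $f_1=\vartheta\phi f$ and $U=\cI f=U_1+U_2$, with $U_1=\cI f_1$.

The function $f-f_1$ is bounded in $\cB$. By Lemma~\ref{Lloc}~(i) and \eqref{hint}, so is $L^\theta U_2$. Near $\Gamma$ we have $\partial_sU_2=i\Delta U_2+ih(1-\vartheta)f$, so all space-time derivatives of $L^\theta U_2$ are bounded there.

By \eqref{f1}, $|D^l(hf_1)|\ls h|s|^{-\nu l}\le L^{-\theta}|s|^{-1-\nu l}$. Hence $L^\theta U_1$ satisfies the bounds in (b) at positive distance from the support of $\phi$, by Lemma~\ref{Lloc}~(ii). Since $U$ does not depend on $\phi$, whose support can be taken arbitrarily close to $\Gamma$, the family $L^\theta U$ satisfies (b).

From now on $\phi$ is fixed. As $hf_1$ vanishes near $s=-T$, space-time derivatives commute with Duhamel's integral. Thus $\|D^lU_1(s)\|_{H^N}\ls L^{-\theta}|s|^{-\nu(l+N)}$, and $L^\theta U$ satisfies (c).

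We turn to (a). By \eqref{f2}, $\|f_1(s)\|_{H^2}\ls|s-s_*|^{-1/2}$ and $\|\Delta f_1(s)\|_1\ls1$. The first bound and \eqref{hint} give $\|U\|_{H^2}\ls L^{-\theta}$. For radial functions the $H^2$ norm controls the $C^1$ norm near $\Gamma$. Together with (b), this gives
\begin{equation}\label{U1}
|U|+|\nabla U|\ls L^{-\theta}\jb x^{-n}.
\end{equation}
The second bound, \eqref{sph2} and \eqref{hint} give $|\Delta U|\ls L^{-\theta}(1+|Ls|^{-1/2})$ on $\Gamma$. Now $\partial_sU=i\Delta U+ihf$, with $|f|\ls|s-s_*|$ on $\Gamma$, and $|\int_{s_*}^s|L\sigma|^{-1/2}d\sigma|\le2|s-s_*|$. Therefore
\[
|U(s,R_j)-U(s_*,R_j)|\ls L^{-\theta}|s-s_*| .
\]
By \eqref{U1}, $L^\theta(\Pi U-U)$ and its time derivatives are bounded in $\cB$. So all these estimates hold for $\Pi U$ as well. Since $\Pi U(s_*,R_j)=0$, the last estimate and \eqref{U1} give $|\Pi U|\ls L^{-\theta}d\jb x^{-n}$.
\end{proof}

\begin{lem}\label{LZ}
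There is a tame family $Z$ with $|Z-Z_0|\ls L^{-\theta}d\jb x^{-n}$ such that
\[
iZ_s+\Delta Z+hF(Z)=G+E_0,
\]
where $G=h\chi F(Z)$ and $|E_0|+|\nabla E_0|\ls L^{-7}h\jb x^{-n}$.
\end{lem}

\begin{proof}
Define $Z_{l+1}=Z_0+\Pi\cI[(1-\chi)F(Z_l)]$. We claim that $L^{l\theta}(Z_l-Z_{l-1})$ is tame for each $l\ge1$. For $l=1$ this follows from Lemma~\ref{Ltame}, since $pF(Z_0)=F'(Z_0)Z_0$. If the claim holds up to $l$, then for large $L$ all convex combinations of $Z_{l-1}$ and $Z_l$ satisfy \eqref{low}. The claim for $l+1$ then follows from Lemma~\ref{Ltame} and
\[
F(Z_l)-F(Z_{l-1})=\int_0^1F'\bigl(\tau Z_l+(1-\tau)Z_{l-1}\bigr)(Z_l-Z_{l-1})\,d\tau .
\]
Fix $l\ge7/\theta$, and take $Z=Z_l$ and $E_0=h(1-\chi)(F(Z_l)-F(Z_{l-1}))$.
\end{proof}

Here $Z$ and $E_0$ are $C^\infty$, while $G$ is only $C^1$ at the zeros of $Z$. For the function $g$, ``smooth'' in Proposition~\ref{Pz} is to be read as $C^1$.

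\begin{proof}[Proof of Proposition~$\ref{Pz}$]
For $t\ge t_0=1/(L^2T)$, let $s=-1/(L^2t)$ and
\[
\cT V(t,x)=\Lambda(Lt)^{-N/2}e^{i\frac{|x|^2}{4t}}V\Bigl(s,\frac x{Lt}\Bigr).
\]
Then $ds=(Lt)^{-2}dt$, $\|\cT V(t)\|_2=\Lambda\|V(s)\|_2$, $J\cT=\frac{2i}L\cT\nabla$, and
\[
(i\partial_t+\Delta)\cT=(Lt)^{-2}\cT(i\partial_s+\Delta),\qquad F(\cT V)=(Lt)^{-2}\cT(hF(V)).
\]
We set $z=\cT Z$, $g=(Lt)^{-2}\cT G$ and $e_0=(Lt)^{-2}\cT E_0$. The equation and (i) are clear. Property (iii) follows from $\Lambda\le L^6$ and \eqref{hint}. Moreover,
\[
z_0(x)=\Lambda L^{-\gamma/\alpha}\,T^{N/2}e^{iT|x|^2/4}Z(-T,Tx).
\]
Since $Z(-T)$ is bounded in $\cB$ and $n\ge2m$, property (ii) follows from \eqref{par}.

\medskip\noindent{\bf Step 1.} Proof of (iv). We have $|z|^\alpha\ls\Lambda^\alpha(Lt)^{-N\alpha/2}$ and $|Jz|\ls|z|/(Ld)$. Write $\zeta=\cT V$. By \eqref{rad}, $|V|\ls L^{1/2}(\|V\|_2+L^{-1}\|\nabla V\|_2)$ near $\Gamma$, where $d^{-1}$ has $L^2$ norm $O(|s-s_*|^{-1/2})$. Hence
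\[
\Lambda\|V/(Ld)\|_2\ls\bigl(1+(L|s-s_*|)^{-1/2}\bigr)\|\zeta^\sharp\|_2 .
\]
By \eqref{pw2}, the estimates in (iv) hold with
\[
A(t)=C\Lambda^\alpha(Lt)^{-N\alpha/2}\bigl(1+|Lt-1|^{-1/2}\bigr).
\]
We have $\int_{t_0}^\infty A\ls\Lambda^\alpha L^{-\gamma}$ and $\int_{1/2L}^\infty A\ls\Lambda^\alpha L^{-1}$, and we conclude by \eqref{par}.

\medskip\noindent{\bf Step 2.} Upper bounds for $\cD g$. We have $\cD g=\cT Y$, where $Y=\cI[\chi F(Z)]$ satisfies $\Delta Y=-iY_s-G$. Therefore
\begin{equation}\label{J2}
J^2\cD g=\cD\tilde g+4t^2g,\qquad\tilde g=4iL^{-2}(Lt)^{-2}\cT G_s .
\end{equation}
By \eqref{ref}, $|Z|+L^{-2}|Z_s|\ls\delta$ on the support of $\chi$. So \eqref{par} gives $|g|+|\tilde g|\ls\Lambda^p\delta^p\le L^{4\eta}\delta^{-2}$. Both functions vanish unless $|t-\frac1L|\ls\delta$. At each time, they are supported in shells of width $O(\delta)$ at distance $O(L\delta)$ from $\Gamma$. Thus
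\begin{equation}\label{gq}
\|g(t)\|_q+\|\tilde g(t)\|_q\ls L^{4\eta}\delta^{\frac1q-2}.
\end{equation}
By \eqref{sph2}, $\|\cD g\|_S+\|\cD\tilde g\|_S\ls L^{4\eta}\delta^{-1/4}\le L^{\frac12+4\eta}$. On the support of $g$ we have $t^2\le\delta$. Since $\frac1a+\frac1r\ge\frac12$ and $\frac1k+\frac1r\ge1$, it follows that
\begin{equation}\label{t2g}
\|t^2g\|_S\ls L^{1+4\eta},\qquad\|t^2g\|_\cZ\ls L^{4\eta}.
\end{equation}
Now \eqref{J2} and \eqref{Jint} give $\|J\cD g\|_S\ls L^{\frac34+4\eta}$. This proves the second estimate in (v).

\medskip\noindent{\bf Step 3.} The limit of $\cD g$. Since $g$ is radial, $\cD g=i\iint\Phi_{\sigma,|x|}\,g(\sigma,x)\,dx\,d\sigma$, and likewise for $\tilde g$. Let $g_j$ be the part of $g$ coming from the $j$th term of $\chi$, and let $c_j(L)=i\iint g_j$. We use \eqref{gq} with $q=1$ and \eqref{sph1} with $\epsilon\le L^{-2/3}$. As $\frac\alpha{24p}\ge\theta$, we obtain, with \eqref{J2} and \eqref{t2g},
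\begin{equation}\label{lim}
\Bigl\|\cD g-\sum_jc_j(L)\Phi_{0,R_j}\Bigr\|_\cZ\ls L^{4\eta-\theta}=L^{-6\eta},\qquad\|J^2\cD g\|_\cZ\ls L^{4\eta}.
\end{equation}
In pseudo-conformal variables,
\[
c_j(L)=i\Lambda^p\iint|Ls|^{-\frac N2-\gamma}e^{i\frac{|x|^2}{4|s|}}\chi_0(\omega_j/\delta)F(Z)\,dx\,ds .
\]
On the support of the integrand, $|Ls|=1+O(L\delta)$, $Z=a_j\omega_j+O(L^{-\theta}\delta)$, and
\[
\frac{|x|^2}{4|s|}=\frac{LR_j^2}4+\frac{L^2R_j^2}4\operatorname{Im}\omega_j+O(L^{2\eta-1}).
\]
The first term belongs to $2\pi\mathbb Z$. By \eqref{par}, all the errors together contribute $O(L^{4\eta-\theta})$. We pass to polar coordinates and substitute $\omega=L^2\omega_j$. Since $\Lambda^p=L^{2(p+2)}$, Lemma~\ref{LA2} gives $c_j(L)=c_j+O(L^{-6\eta})$, where
\begin{equation}\label{cj}
c_j=i\,|\mathbb S^{N-1}|\,R_j^{N-1}\,I(R_j^2/4)\,F(a_j),\qquad I(R_j^2/4)\ne0 .
\end{equation}
Let $\mu=\sum_jc_j\mu_{R_j}$. Since $J^2e^{it\Delta}\mu=e^{it\Delta}(|x|^2\mu)\in\cZ$, we deduce from \eqref{lim} and \eqref{Jint} that
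\begin{equation}\label{lim2}
\|(\cD g-e^{it\Delta}\mu)^\sharp\|_\cZ\ls L^{-\eta}.
\end{equation}

\medskip\noindent{\bf Step 4.} Choice of $R_j$ and $a_j$. We have $Q=|\mathbb S^{N-1}|\int_0^\infty Q(R)R^{N-1}\mu_R\,dR$. We first truncate this integral to a compact subinterval of $(0,\infty)$, using $\|e^{it\Delta}f\|_\cZ\ls\|f\|_1+\|f\|_{r'}$. We then replace it by a Riemann sum with rational nodes $R_j$, using \eqref{sph1}. This gives a measure $\mu=\sum c_j\mu_{R_j}$, with $c_j>0$, for which $e^{it\Delta}(\mu-Q)$ and $e^{it\Delta}(|x|^2(\mu-Q))$ are as small in $\cZ$ as we wish. By \eqref{Jint} we can arrange that $\|(e^{it\Delta}(\mu-Q))^\sharp\|_\cZ\le\kappa/2$. As $F$ is a bijection of $\C\setminus\{0\}$, we can choose $a_j$ so that \eqref{cj} holds. The first estimate in (v) now follows from \eqref{lim2}.
\end{proof}

\section{Proof of Theorem~\ref{T2}}\label{sT2}

Multiplying $u$ by a constant, we may assume $\lambda=1$. Fix $m\in\mathbb N$ and a small $\kappa>0$, and apply Proposition~\ref{Pz} with $L$ large. In this section, implicit constants depend only on $N$ and $\alpha$.

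Let $\phi\in C_c^\infty$ be radial and equal to $1$ on the unit ball. Let $u$ be the solution of $iu_t+\Delta u+F(u)=0$ with $u(t_0,x)=\phi(x/M)z(t_0,x)$. We take $M\ge1$ so large that $\zeta=u-z$ satisfies $\|\zeta^\sharp(t_0)\|_2\le L^{-1}$. The solution $u$ is global, radial and continuous in $\Sigma$, and $u$, $\nabla u$, $xu$ belong locally to the Strichartz spaces \cite{Caz}.

The function $L^{-2/\alpha}u(t_0+t/L^2,x/L)$ solves \eqref{NLS} with $u_0=\phi(\cdot/LM)z_0\in C_c^\infty$. By Proposition~\ref{Pz}~(ii), $u_0$ lies in any prescribed neighborhood of $0$ in $\mathcal S(\R^N)$ if $m$, and then $L$, are large. It therefore suffices to prove that
\begin{equation}\label{goal}
\liminf_{t\to\infty}\|u(t)\|_{L^2(|x|\le R_0)}>0 .
\end{equation}

\medskip\noindent{\bf Step 1.} The interval $(0,3)$. Set $\zeta_0=1_{\{t\ge t_0\}}e^{i(t-t_0)\Delta}\zeta(t_0)$ and
\[
e_1=\cE(z,\zeta)-e_0,\qquad P=e^{it}Q,\qquad\rho=\zeta-P,\qquad f=F(\zeta)-F(P),
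\]
where $\zeta=0$ for $t<t_0$. For all $t>0$,
\begin{align}
\zeta&=\cD g+\zeta_0+\cD e_1+\cD F(\zeta),\label{dz}\\
\rho&=(\cD g-e^{it\Delta}Q)+\zeta_0+\cD e_1+\cD f.\label{dr}
\end{align}
Let $\tau\le3$ be such that $\|\rho\|_{L^k((0,\tau),L^r)}\le1$. Then $V=|\zeta|+|P|$ is $O(1)$ in $L^k((0,\tau),L^r)$. We apply Lemma~\ref{LG} in $S$ to \eqref{dz} and to its image under $J$. We use $F(\zeta)^\sharp\ls V^\alpha\zeta^\sharp$ and Proposition~\ref{Pz}~(iii),~(iv); the term $\cE(z,\zeta)$ is absorbed because $\int A\le L^{-\theta}$. This gives
\[
\|\zeta^\sharp\|_{S(0,t)}\ls L^{-1}+\|(\cD g)^\sharp\|_{S(0,t)},\qquad t\le\tau.
\]
The right-hand side equals $L^{-1}$ if $t\le\frac1{2L}$, and is always $O(L^{\frac34+\theta})$. Using (iii) and (iv) again, we obtain
\begin{equation}\label{e1}
\|\zeta^\sharp\|_{S(0,\tau)}\ls L^{\frac34+\theta},\qquad\|(\zeta_0+\cD e_1)^\sharp\|_{S(0,\tau)}\ls L^{-\theta}\le\kappa .
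\end{equation}
By \eqref{pw1},
\begin{equation}\label{fpw}
|f|\ls V^\alpha|\rho|,\qquad|Jf|\ls V^\alpha|J\rho|+|\rho|^\alpha|JP| .
\end{equation}
We now apply Lemma~\ref{LG} in $\cY$ to \eqref{dr}. By Proposition~\ref{Pz}~(v) and \eqref{e1}, $\|\rho\|_{\cY(0,\tau)}\ls\kappa$. For small $\kappa$, a continuity argument shows that we may take $\tau=3$. Then $\||\rho|^\alpha JP\|_{\cY_1}\ls\kappa^\alpha$, and the same argument for $J\rho$ gives
\begin{equation}\label{rho}
\|\rho^\sharp\|_\cY+\|f^\sharp\|_{\cY_1}\ls\kappa^\alpha .
\end{equation}

\medskip\noindent{\bf Step 2.} Removing a free wave. The function $\rho(3)$ need not be small in $L^2$. We split $f$ on $(0,3)$ into
\[
f_1=1_{(0,2)}\phi f,\qquad f_2=1_{(0,2)}(1-\phi)f,\qquad f_3=1_{(2,3)}f,
\]
and for $t\ge3$ we set
\[
y=\cD g-e^{it\Delta}Q+\cD f_1,\qquad w=\zeta-y .
\]
Then $y$ solves the free equation. It belongs to $C([3,\infty),\Sigma)$, because $g$ and $f_1$ have compact support and lie in $L^\infty W^{1,(\alpha+2)'}$. By \eqref{rho}, and since $\frac rp\ge r'$, the norm of $f_1^\sharp$ in $L^1(L^1\cap L^{r'})$ is $O(\kappa^\alpha)$. Together with Proposition~\ref{Pz}~(v), this gives
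\begin{equation}\label{y}
\|y^\sharp(t)\|_q\ls\kappa^\alpha t^{-\beta_q},\qquad t\ge3,\quad r\le q\le\infty .
\end{equation}
By \eqref{rho}, $\|f_3^\sharp\|_{S_1}\ls\kappa^\alpha$. By \eqref{rad} and \eqref{Jint}, $\|\rho\|_{L^q(|x|\ge1)}\ls t^{-1/2}\|\rho^\sharp\|_r$ for $t\le2$ and $q\ge r$. We take $q=N\alpha/\beta\ge r$, so that $\frac\alpha q+\frac1r=\frac12$. Then \eqref{fpw} gives
\[
\|f_2^\sharp(t)\|_2\ls t^{-\alpha/2}\bigl(\|\rho^\sharp\|_r^p+\|\rho^\sharp\|_r^\alpha\bigr).
\]
Since $\frac pk+\frac\alpha2<1$, H\"older's inequality yields $\|f_2^\sharp\|_{L^1L^2}\ls\kappa^{\alpha^2}$. At $t=3$, \eqref{dr} reads $w-P=\zeta_0+\cD(e_1+f_2+f_3)$. Hence
\begin{equation}\label{w3}
\|w(3)-e^{3i}Q\|_{(3)}\ls\kappa^{\alpha^2}.
\end{equation}
The norms $\|y\|_2$ and $\|Jy\|_2$ are constant in time. So \eqref{e1} and \eqref{w3} also give $\|y^\sharp(t)\|_2\ls L^{\frac34+\theta}$ for $t\ge3$.

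\medskip\noindent{\bf Step 3.} The interval $(3,\infty)$. We have
\[
iw_t+\Delta w+F(w)=-e,\qquad e=e_1+F(w+y)-F(w).
\]
By Proposition~\ref{Pz}~(iv),
\[
\|e_1\|_{(t)}\ls L^{\frac34+\theta}A(t)\bigl(1+\|w\|_{(t)}\bigr)+\|e_0^\sharp\|_2 .
\]
By \eqref{pw1} and \eqref{y}, and since $r\le2p\le\frac2{1-\alpha}$,
\begin{align*}
\|F(w+y)-F(w)\|_{(t)}&\ls\|y\|_\infty^\alpha\|w\|_{(t)}+\|y^\sharp\|_{2p}^p+\|w\|_2^\alpha\|y^\sharp\|_{\frac2{1-\alpha}}\\
&\ls\kappa^{\alpha^2}t^{-N\alpha/2}\bigl(1+\|w\|_{(t)}\bigr).
\end{align*}
Therefore $\|e\|_{(t)}\le\tilde A(t)(1+\|w\|_{(t)})$, with $\int_3^\infty\tilde A\ls L^{-\theta}+\kappa^{\alpha^2}$. In addition, $|e|\ls(|z|^\alpha+|y|^\alpha)(|w|+|y|)+|e_0|$. So $xe$, like $Je$, belongs to $L^1_{\rm loc}L^2$, and $e\in L^1_{\rm loc}([3,\infty),\Sigma)$.

If $\kappa$ is small and $L$ is large, Proposition~\ref{Ptrap} applies to $w$, by \eqref{w3}. Since $u=w+y+z$ and $\|y(t)\|_\infty+\|z(t)\|_\infty\to0$, we obtain \eqref{goal}. Finally, every free solution in $L^2$ tends to $0$ in $L^2_{\rm loc}$, so $u$ does not scatter. \qed

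\appendix
\section{Elementary estimates}\label{sA}

For $0<\alpha<1$ we have $|F'(z+\zeta)-F'(z)|\ls\min\{|\zeta|^\alpha,|z|^{\alpha-1}|\zeta|\}$. Moreover $J=2it\,e^{i|x|^2/4t}\nabla e^{-i|x|^2/4t}$, and $F$ commutes with multiplication by functions of modulus one. The chain rule therefore gives
\begin{equation}\label{pw1}
\begin{split}
|F(f+g)-F(f)|&\ls(|f|+|g|)^\alpha|g|,\\
|J(F(f+g)-F(f))|&\ls(|f|+|g|)^\alpha|Jg|+|g|^\alpha|Jf|,
\end{split}
\end{equation}
and, where $f\ne0$,
\begin{equation}\label{pw2}
|\cE(f,g)|\ls|f|^\alpha|g|,\qquad|J\cE(f,g)|\ls|f|^\alpha\Bigl(|Jg|+\frac{|Jf|}{|f|}|g|\Bigr).
\end{equation}
The same formula for $J$, and the inequality $\|\nabla f\|_q^2\ls\|f\|_q\|\Delta f\|_q$, give
\begin{equation}\label{Jint}
2t\,|\nabla|f||\le|Jf|,\qquad\|Jf\|_q^2\ls\|f\|_q\|J^2f\|_q\quad(1\le q\le\infty).
\end{equation}
For radial $f$ and $2\le q<\infty$, integrating the radial derivative of $|f|^q$ from $|x|$ to $\infty$ gives Strauss's inequality
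\begin{equation}\label{rad}
|x|^{N-1}|f(x)|^q\ls\|f\|_q^{q-1}\|\nabla|f|\|_q .
\end{equation}

The next lemma is a complex-valued version of inequalities of Maz'ya and of Ka{\l}amajska and Peszek; see \cite{KP}.

\begin{lem}\label{LA1}
Let $-1<\nu\le0$ and $m\ge2$, and let $'$ be a directional derivative. For all $f\in C_c^\infty(\R^N,\C)$,
\[
\int_{\{f'\ne0\}}|f|^\nu|f'|^m\le C\int|f|^{\nu+\frac m2}|f''|^{\frac m2}.
\]
\end{lem}

\begin{proof}
Let $M=(|f|^2+\epsilon^2)^{1/2}$. The derivative of $M^\nu|f'|^{m-2}\operatorname{Re}(\bar ff')$ is
\[
M^\nu|f'|^m+\nu M^{\nu-2}|f'|^{m-2}\bigl(\operatorname{Re}(\bar ff')\bigr)^2+O\bigl(M^\nu|f||f'|^{m-2}|f''|\bigr),
\]
and its integral vanishes. The first two terms add up to at least $(1+\nu)M^\nu|f'|^m$. H\"older's inequality then gives $\int M^\nu|f'|^m\le C\int M^\nu|ff''|^{m/2}$. Let $\epsilon\downarrow0$.
\end{proof}

\begin{lem}\label{LA2}
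Let $0<\alpha<1$ and $\xi>0$, and let $\chi_0\in C_c^\infty(\C)$ equal $1$ near $0$. There exists $I(\xi)\ne0$ such that, for every $M$,
\[
\int_\C e^{i\xi\operatorname{Im}\omega}\chi_0(\omega/R)F(\omega)\,d\omega=I(\xi)+O(R^{-M})\quad\text{as }R\to\infty,
\]
where $d\omega$ is Lebesgue measure on $\C=\R^2$.
\end{lem}

\begin{proof}
The function $F$ is homogeneous and smooth away from $0$, and hence so is the distribution $\widehat F$. The integral is the convolution of $\widehat F$ with an approximate identity, evaluated at $(0,-\xi)$. So it converges to $I(\xi)=\widehat F(0,-\xi)$. Its derivative in $R$ is $R^{p+1}\widehat\varphi(0,-R\xi)$, where $\varphi=-(\omega\cdot\nabla\chi_0)F\in C_c^\infty$. This gives the rate of convergence.

Since $F(e^{i\tau}\omega)=e^{i\tau}F(\omega)$, the function $|\widehat F|$ is radial and homogeneous. If $I(\xi)=0$, then $\widehat F$ is supported at the origin and $F$ is a polynomial. This is impossible for $0<\alpha<1$.
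\end{proof}

\end{document}
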